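# Judgmental computation is conservative: full coherence for weak type theories, and cubical type theory over HoTT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that intensional type theory, with its usual judgmental rules, is Morita equivalent to the variant in which nothing computes judgmentally and no type former commutes with substitution. Uniqueness of identity proofs is not assumed. The theorem covers extensional Π-types, inductive types, pushouts, universes and arbitrary axioms, including univalence. It proves Bocquet's conjecture on weakly stable identity types and answers the "weak J" question. By the same method, the cubical type theory of Cohen, Coquand, Huber and Mörtberg is conservative over homotopy type theory.

## 1. Introduction

A type former can be weak in two ways. It may commute with substitution only up to equivalence, and its computation rules may hold only up to identifications. Bocquet [B21] showed that every model with weakly stable weak identity types is equivalent to one with strictly stable weak identity types. He conjectured that the two theories are Morita equivalent. He presented this as one step towards comparing fully weak type theories with fully strict ones.

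We prove the whole comparison. We then apply the method to a theory with many more judgmental equations than homotopy type theory (HoTT). Section 2 gives the precise statements.

- **Theorem A.** Imposing stability under substitution, judgmental β- and η-rules, or strict closure of universes is a Morita equivalence.
- **Theorem B.** A type of HoTT that is inhabited in cubical type theory [CCHM] is inhabited in HoTT.

Our Π-types always satisfy function extensionality. Section 7 shows that Theorem A fails without it.

### Previous results

*Stability.* Lumsdaine and Warren [LW] strictify individual models that satisfy an exponentiability condition. Bocquet [B21] removes that condition for weak computation rules, and leaves Morita equivalence as a conjecture.

*Computation rules.* Altenkirch et al. [A+] asked whether the judgmental rule for J is conservative over the propositional one. With uniqueness of identity proofs (UIP), conservativity theorems are due to Hofmann [H], Winterhalter [W], Bocquet [B20], and Kapulkin and Li [KL]. Without UIP, Isaev [I] treats the unit type, and Spadetto [Sp] treats judgments that essentially concern sets. Bocquet [B23a] reduces the general problem to a conjecture and a 0-truncatedness condition, both left open there.

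*Cubical type theory.* Kraus [K] calls its conservativity one of the central open problems of HoTT, and obtains results for a simplified cubical theory.

*Internal languages.* The theorems of [KS, NU, Ch] compare strict type theories with ∞-categories. Extensions to univalent universes are announced in [X1, X2]. We do not use these results.

### Method

In homotopical presheaves on a model, we nullify the singleton types $\sum_y \mathrm{Id}(x,y)$ of the model. The nullifications of its types form a univalent universe $\mathcal R$. The key fact is that $\mathcal R$ is itself null (Proposition 3.2). It follows that $\mathcal R$ inherits every type former, and that a logical relation ties it to the original model. Judgmental equations are then obtained by making contractible choices carefully.

Several ingredients come from elsewhere. Gluing along relations is as in [S15], and the use of a subterminal object is as in [St]. Strictifying inside a presheaf ∞-topos appears in [NU]. A different univalent completion of models appears in [B23b]. Section 4 generalizes Swan's identity types [CCHM, §9.1], and Section 6 follows the subuniverse models of [CRS].

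We work in ZFC with a proper class of inaccessible cardinals. Syntax means the initial model.

## 2. Theories and statements

### 2.1 Signatures

Models are categories with families (CwFs) with extra operations. Morphisms preserve everything strictly.

A *sort* is a finite list of entries of the forms
$$X:[\Xi]\,\mathsf{ty},\qquad x:[\Xi]\,A,\qquad v:=[\Xi]\,o(p).$$
Here $\Xi$ is a telescope of bound variables, and $\Xi,A,p$ are obtained from earlier entries by substitution. The third form is a *call* of an operation $o$. We write calls inline, with repeated occurrences sharing one call.

A *signature* is a list of operations $o$, each with a premise sort $P_o$ and a conclusion sort $O_o$ over $P_o$. These sorts call only earlier operations.

A *type former* has a sort of *parameters*, a sort of *packages*, and sorts of *problems* with their *solutions*. Its formation operation takes parameters to a package. Its elimination operations take parameters, a call of the formation operation, and a problem, and return a solution.

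Our signatures contain Id and any selection of the other formers below.

- **Id.** The parameters are $A$ and $x:A$. A package is $I:[y:A]\,\mathsf{ty}$ with $r:I(x)$, written $\mathrm{Id}(x,y)$ and $\mathsf{refl}$. A problem is $M:[y,p:I(y)]\,\mathsf{ty}$ with $d:M(x,r)$. A solution is $j:[y,p]\,M(y,p)$ with $\beta:\mathrm{Id}(d,j(x,r))$.
- **Π.** The parameters are $A$ and $B:[a:A]\,\mathsf{ty}$. A package is $D$ with $\mathsf{app}:[f:D,a]\,B(a)$. There are two problems.
  - Given $b:[a]\,B(a)$, a solution is $\lambda b:D$ with $\beta:[a]\,\mathrm{Id}(b(a),\mathsf{app}(\lambda b,a))$.
  - Given $f,g$ and $h:[a]\,\mathrm{Id}(\mathsf{app}(f,a),\mathsf{app}(g,a))$, a solution is $p:\mathrm{Id}(f,g)$ with a term of $[a]\,\mathrm{Id}(\mathsf{happly}(p,a),h(a))$.
- **$0$, $1$, $+$, $\Sigma$, $\mathsf N$, $\mathsf W$ and pushouts**, with the rules of [UF]. A package is a type $D$ with its constructors. A problem is a motive $M:[w:D]\,\mathsf{ty}$ with a method for each constructor. A solution is $j:[w]\,M(w)$ together with, for each constructor, an identification $\beta$ between the two sides of its computation rule. The former $\mathsf W$ requires Π.

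A signature may also contain *constants*, which are operations without premises.

- **Universes** $(U_n:\mathsf{ty},\ \mathrm{El}_n:[u:U_n]\,\mathsf{ty})$, for $n\in\mathbb N$.
- **Closure constants** $[\Xi]\,(t:U_n,\ e:\mathrm{El}_n t\simeq B)$, with $\Xi$ a closed telescope. Here $B$ is $U_i$ or $\mathrm{El}_i(a)$ for some $i<n$, or is produced by a former whose type parameters all have the form $\mathrm{El}_n(-)$. For example, closure under Π has $\Xi=(a:U_n,\ b:\mathrm{El}_n a\to U_n)$.
- **Axioms**, meaning any further constants.

The sort $X\simeq Y$ consists of a map, a left inverse, a right inverse and the two homotopies.

### 2.2 Models and equations

A *weakly stable model* assigns a conclusion $o_\Gamma(p)$ to each context $\Gamma$ and each list of premises $p$ over $\Gamma$, with no naturality condition.

- A call $[\Xi]\,o(p)$ among the premises is filled by a triple $(\Gamma_0,p_0,\gamma:\Gamma.\Xi\to\Gamma_0)$ such that $p_0[\gamma]$ and $p$ have the same types and terms. Its value is $o_{\Gamma_0}(p_0)[\gamma]$.
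- A call in a conclusion has the value $o_{\Gamma.\Xi}(p)$.
- Constants are given once, in the empty context $\diamond$, and then weakened.

For the signature consisting of Id alone, this is the definition in [B21].

A model is *stable* if $o_\Gamma(p)$ depends only on the values in $p$ and commutes with substitution. On top of stability we may impose any set of the following equations.

- **(β)** for a former. The computation rules of its point constructors hold judgmentally, and their witnesses $\beta$ are $\mathsf{refl}$. For Π this refers to the first problem.
- **(η)** for Π, Σ or 1, provided its (β) is imposed.
- **(U)** for a closure constant. The types $\mathrm{El}_n t$ and $B$ are equal, and $e$ is the identity equivalence.

A *theory* is a signature with such a choice of equations. We write $T_{ws}$ for the theory with no equations, $T_w$ for stability alone, and $T_s$ for all the equations. Thus $T_s$ is ordinary intensional type theory with function extensionality and strict Tarski universes. These are generalized algebraic theories, so for $T\subseteq T'$ the inclusion of $T'$-models into $T$-models has a left adjoint $L$.

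A *trivial fibration* is a morphism that is surjective on the types over each context and on the terms of each type. A model is *cofibrant* if maps out of it lift along trivial fibrations. The initial model is cofibrant, as is every model freely generated by types and terms.

A morphism $F:\mathcal C\to\mathcal D$ is a *weak equivalence* if every type over $F\Gamma$ is equivalent to some $FA$, and every term of a type $FA$ is identified with some $Fa$.

> **Theorem A.** Let $T\subseteq T'$ be theories over the same signature. For every cofibrant $T$-model $\mathcal C$, the unit $\mathcal C\to L\mathcal C$ is a weak equivalence.

This is Morita equivalence in the sense of [I, B21]. The case $T_{ws}\subseteq T_w$ with only Id is Bocquet's conjecture. Adding (β) for Id answers the question of [A+]. By cofibrant replacement, every weakly stable model is joined to a $T_s$-model by a span consisting of a trivial fibration and a weak equivalence.

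### 2.3 Cubical type theory

Consider the signature with Id, Π, Σ, $\mathsf N$, all the $U_n$ with their usual closure constants, and the univalence axioms
$$[a:U_n]\ \mathsf{isContr}\Big(\sum_{b:U_n}\mathrm{El}_n a\simeq\mathrm{El}_n b\Big).$$
Let $\mathsf{HoTT}$ and $\mathsf{HoTT}_w$ be the corresponding theories $T_s$ and $T_w$.

Let $\mathsf{Cub}$ be the theory of [CCHM] with Π, Σ, $\mathsf N$, Path, Id, systems, Glue, and composition **with all its computation rules**. We give it a hierarchy of Tarski universes with strictly decoding codes for these types and for the smaller universes. The lifting maps between universes commute with the codes.

There is a standard translation $\tau$ of $\mathsf{HoTT}$, and hence of $\mathsf{HoTT}_w$, into $\mathsf{Cub}$. It sends function extensionality and univalence to cubical proofs of them. For $\mathsf{HoTT}_w$ we may also translate Id as Path.

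> **Theorem B.** Let $\Gamma\vdash A$ be a type of $\mathsf{HoTT}$ or of $\mathsf{HoTT}_w$. If $\tau\Gamma\vdash\tau A$ is inhabited in $\mathsf{Cub}$, then $\Gamma\vdash A$ is inhabited in the original theory.

Theorem B concerns inhabitation. We do not claim a Morita equivalence for $\mathsf{Cub}$, and we do not treat cubical higher inductive types.

## 3. The univalent completion of a model

### 3.1 Setting

Let $\mathcal K$ be a small CwF, equipped with subpresheaves $\mathrm{Inst}_o(p)\subseteq O_o(p)$ of *instances*. Here sorts are read as presheaves: binders are dependent products, and a call $o(p)$ ranges over $\mathrm{Inst}_o(p)$. In a model, the instances are the values $o_\Gamma(p)[\gamma]$. Every $p$ then has an instance, and has exactly one if the model is stable.

The *ambient* topos $\mathcal E$ will consist of simplicial or cubical presheaves on $\mathcal K$. Its fibrant families interpret HoTT, with propositional truncation and univalent universes $\mathcal V_0\subseteq\mathcal V_1\subseteq\dots\subseteq\mathcal V$. The presheaves $\mathrm{Ty}$, $\mathrm{Tm}$ and $\mathrm{Inst}_o$ are fibrant sets in $\mathcal V_0$.

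We reason in this ambient HoTT. We write $=$ for its identity type and $\equiv$ for strict equality. For $A:\mathrm{Ty}$ we often write $A$ for $\mathrm{Tm}(A)$.

A *generator* is a type $S=\sum_{y:A}I(y)$, where $(I,r)$ is an instance of Id at $(A,x)$. It is pointed by $s_0=(x,r)$. We assume the following.

- **(H1)** Each $\mathrm{Inst}_o(p)$ is merely inhabited.
- **(H2)** Each $A:\mathrm{Ty}$ satisfies choice: $\prod_{a:A}\|X(a)\|\to\|\prod_{a:A}X(a)\|$.
- **(H3)** The nullification $\eta:X\to\bigcirc X$ at the generators exists, and $\bigcirc A$ lies in $\mathcal V_0$ for $A:\mathrm{Ty}$.

Choice extends to iterated sums of types $\mathrm{Tm}(A)$, and so to generators. We use it without comment when proving propositions.

Recall from [RSS] that $Z$ is *null* if $Z\to Z^S$ is an equivalence for every generator $S$. Null types are closed under sums, identity types and arbitrary products. A type $C$ is *$\bigcirc$-connected* if $\bigcirc C$ is contractible, and a map is $\bigcirc$-connected if its fibres are. Restriction along such a map is an equivalence on sections of null families.

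A *reflection* is a $\bigcirc$-connected map into a null type. Equivalently, it is a map into a null type that $\bigcirc$ inverts. Since generators are pointed, all propositions are null. Hence reflections are surjective.

Define
$$\mathcal R=\sum_{X:\mathcal V}\Big\|\sum_{A:\mathrm{Ty}}\bigcirc A\simeq X\Big\|.$$
Let $\mathcal R_n$ be its part over $\mathcal V_n$. By (H3), the inclusion $\mathcal R_n\to\mathcal R$ is an equivalence. Our last hypothesis is first used in §3.4.

- **(H4)** Either every family that is $n$-connected for all $n$ is contractible, or $\mathcal R$ is closed under ambient Π-types.

### 3.2 The universe $\mathcal R$ is null

**Lemma 3.1.** For a generator $S$ and $M:S\to\mathrm{Ty}$, the type $\prod_s\big(\bigcirc M(s_0)\simeq\bigcirc M(s)\big)$ is merely inhabited.

*Proof.* Write $x\sim y$ if there merely are an instance $(I,r)$ at $x$ and an element of $I(y)$. By elimination, any other instance at $x$ would do as well. For sections $f,g$ of a family $S\to\mathrm{Ty}$ we have
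$$f(s_0)\sim g(s_0)\ \Longrightarrow\ f(s)\sim g(s)\text{ for all }s.\tag{1}$$
To see this, choose instances $I_s$ at $f(s)$ and eliminate into $I_s(g(s))$. By (1), $\sim$ is an equivalence relation, every map $A\to B$ preserves it, and every map $S\to B$ is constant up to $\sim$.

In this proof, "injective" and "bijective" refer to $\sim$-classes. A *transport* is a family $t_s:M(s_0)\to M(s)$ with $t_{s_0}u\sim u$ for all $u$. Transports merely exist, by elimination and choice. We show that every $t_s$ is bijective.

Choose instances $(I_y,r_y)$ at all $y:A$. By elimination, choose $p^{-1}:I_y(x)$ for all $s=(y,p)$, with $r^{-1}\sim r_x$.

*First suppose that $M(y,p)=B(y)$.* Choose transports $t^y$ for $B$ along $I_y$. By (1), $t^y_{(x,p^{-1})}t_su\sim u$, so $t_s$ is injective. This applies to all transports of this kind, including $t^y_{(x,p^{-1})}$. That map is therefore bijective, and so is $t_s$.

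There are two consequences for $a\sim a_1$. There merely is a bijection $B(a)\to B(a_1)$. Also, given a family of maps $h_z:C\to B(z)$ with $h_a$ bijective, $h_{a_1}$ is bijective, because by (1) it agrees up to $\sim$ with $h_a$ followed by a transport.

*Now let $M$ be arbitrary.* For $s=(y,p)$, choose maps $f_s:I_y(z)\to I(z)$ for all $z$, with $f_s(r_y)\sim p$. By (1), $f_s(p^{-1})\sim r$. Choose composites
$$l_s:M(y,p)\to M(y,f_sr_y)\to M(x,f_sp^{-1})\to M(x,r).$$
The outer maps are bijections from the first consequence. The middle map is a transport along $I_y$ for the family $(z,q)\mapsto M(z,f_sq)$. At $s_0$ the middle map is bijective by the second consequence, since $r_x\sim r^{-1}$.

By (1), $l_st_s\sim l_{s_0}t_{s_0}$ pointwise, and the latter map is bijective. So all transports are injective. Then $l_s$ is injective, hence bijective, and so $t_s$ is bijective.

Finally, $a\sim a_1$ implies $\|\eta a=\eta a_1\|$, since maps from a generator to a null type are constant. By choice, a bijective map merely has an inverse up to $\sim$. By choice again, $\bigcirc$ sends it to an equivalence. ∎

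**Proposition 3.2.** $\mathcal R$ is null.

*Proof.* For $X,Y:\mathcal R$, the type $X=Y$ is equivalent to $X\simeq Y$, which is null. So $\mathcal R\to\mathcal R^S$ is an embedding. Given $Y:S\to\mathcal R$, choice merely gives $M:S\to\mathrm{Ty}$ with equivalences $\bigcirc M(s)\simeq Y(s)$. By Lemma 3.1 and univalence, $Y$ is merely constant. So the embedding is surjective. ∎

**Lemma 3.3.** Let $X$ be an iterated sum of types in $\mathcal R$. Then $X$ satisfies choice for null families. If $X$ is 0-connected, it is contractible.

*Proof.* For null $Z$ we have $\prod_{x:\bigcirc A}Z(x)\simeq\prod_{a:A}Z(\eta a)$, so (H2) applies. Iterating gives the first claim. For the second, apply it to the family $x\mapsto(x_0=x)$. ∎

### 3.3 Relations

A relation $R$ between $X$ and $X'$ is *functional* if each $\sum_{x'}R(x,x')$ is contractible. Then $R(x,x')\simeq(\bar x=x')$ for a map $x\mapsto\bar x$, which we call the *transform*. We call $R$ surjective, or a reflection, if its transform is.

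For $A:\mathrm{Ty}$ and $A':\mathcal R$, let $\mathrm{Rel}(A,A')$ be the type of $\mathcal V$-valued relations that are reflections. A *glued type* is a triple $\mathbf A=(A,A',A^R)$ with $A^R:\mathrm{Rel}(A,A')$. Its *glued elements* $\mathbf a=(a,a',a^R)$, with $a^R:A^R(a,a')$, form a type $|\mathbf A|$. The projection $|\mathbf A|\to A$ is an equivalence, and $|\mathbf A|\to A'$ is a reflection.

We interpret each sort as a triple $(\Theta,\Theta',\Theta^R)$ of two types and a relation. The *primed* part $\Theta'$ depends only on the primed parts of earlier entries. At the same time we choose, one operation after another, functions
$$o':\prod_{p':P_o'}O_o'(p'),\qquad o^R:\prod_{\mathbf p}\ \prod_{v:\mathrm{Inst}_o(p)}O_o^R\big(v,o'(p')\big).$$
The interpretation has five clauses.

- The sort $\mathsf{ty}$ gives $(\mathrm{Ty},\mathcal R,\mathrm{Rel})$.
- A type $A$ gives $(\mathrm{Tm}(A),A',A^R)$.
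- A binder $[a:A]\,\Theta$ gives $\prod_a\Theta$ and $\prod_{a'}\Theta'$, with $f$ and $f'$ related by $\prod_{\mathbf a}\Theta^R(fa,f'a')$.
- A list gives dependent sums in all three components.
- A call $o(p)$ gives $(\mathrm{Inst}_o(p),1,1)$. Later entries see the glued value $(v,o'(p'),o^R(\mathbf p,v))$.

**Lemma 3.4.** For every sort whose calls have been interpreted, $\Theta'$ is null and $\Theta^R$ is functional and surjective. In particular:

$$\text{if $\Theta'$ is a proposition, then every $\Theta^R(\theta,\theta')$ is contractible.}\tag{2}$$

*Proof.* We use induction on the sort. For $\mathsf{ty}$, nullity is Proposition 3.2. Functionality is the uniqueness of reflections together with univalence. Surjectivity is the definition of $\mathcal R$. Types and lists are immediate, and calls follow from (H1).

For a binder, $\Theta^R(fa,f'a')\simeq(\overline{fa}=f'a')$. So the type of $f'$ related to $f$ is a fibre of the restriction map
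$$\prod_{a':A'}\Theta'(a')\to\prod_{\mathbf a:|\mathbf A|}\Theta'(a').$$
This map is an equivalence, which proves functionality. Surjectivity follows from choice over $|\mathbf A|\simeq A$. ∎

For a constant we can therefore always take $o'$ to be the transform of its value, with its canonical $o^R$. Later we sometimes make other choices.

### 3.4 Type formers

Call a primed Id-package $(I',r')$ *universal* if $\sum_{y'}I'(y')$ is contractible. Call any other primed package *universal* if each of its primed problems merely has a solution. We treat the formers in order, with Id first and Π before $\mathsf W$.

**Proposition 3.5.** For each former:

(a) The transform of every instance of the formation operation is universal.

(b) For all primed parameters, the type of universal packages is contractible. All solution types of a universal package are contractible.

(c) For Id, Π, Σ and 1, the ambient construction lies in $\mathcal R$ and is universal.

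(d) The functions $o'$ can be chosen with universal packages. For **any** such choice, all the types $O^R_o(v,o'(p'))$ are contractible, so the functions $o^R$ exist.

*Proof.* First, (d) follows from (a) and (b). For formation, the type in question is $\bar v=o'(p')$, a path type in the contractible subtype of universal packages. For elimination, use (2).

*Identity types.* Let $(I',r')$ be the transform of an instance. The map $\sum_yI(y)\to\sum_{y'}I'(y')$ is a sum of reflections, hence a reflection. Its domain is a generator, so its codomain is contractible. This proves (a). By surjectivity and (H1), all primed parameters merely have a universal package. Such a package is equivalent to the ambient identity family. Now (b) and (c) follow from univalence and path induction.

*Part (a) for the other formers.* By surjectivity, a primed problem is merely related to a problem in $\mathcal K$. That problem merely has a solution by (H1), and the transform of this solution solves the primed problem. As before, all primed parameters then merely have a universal package.

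*Products.* The two solution types are the fibres of $\mathsf{app}:D\to\prod_{a'}B'(a')$ and of its action on paths. So a package is universal exactly when $\mathsf{app}$ is 0-connected. For (b) and (c) it suffices to show that $\mathsf{app}$ is then an equivalence. If $\mathcal R$ is closed under Π, apply Lemma 3.3 to its fibres.

In the other case of (H4), fix $f:D$. The type of universal packages is null, being a subtype of a null type. So by Lemma 3.3 we may choose, for all $g:D$, universal packages $D_g$ for the families $a'\mapsto(fa'=ga')$. They give a 0-connected map
$$\sum_{g:D}D_g\longrightarrow\sum_{g:D}\prod_{a'}(fa'=ga')\simeq\mathrm{fib}_{\mathsf{app}}(\mathsf{app}\,f).$$
The target is 0-connected, so the source is too. By Lemma 3.3 the source is contractible.

Suppose that $\mathsf{app}$ is $n$-connected for all universal packages. Then the displayed map is $n$-connected, so its target is $(n+1)$-connected [UF, §7.5]. Every fibre of $\mathsf{app}$ is merely of this form. By induction, $\mathsf{app}$ is $n$-connected for all $n$, and hence an equivalence.

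*Inductive types and pushouts.* We use the standard description of paths between solutions [AGS, So]. The type of paths from $(j_1,\beta_1)$ to $(j_2,\beta_2)$ is the solution type of another problem, with motive $w\mapsto(j_1w=j_2w)$. Its methods are the actions of the original methods on paths, conjugated by $\beta_1$ and $\beta_2$. This motive lies in $\mathcal R$.

So, for a universal package, the solution types are merely inhabited and their path types are again solution types. They are therefore $n$-connected for all $n$. They are contractible by the first case of (H4), or by Lemma 3.3 in the second case.

Taking constant motives shows that a universal package has a contractible type of homomorphisms to every package in $\mathcal R$. By univalence, universal packages are unique. This proves (b).

For Σ, elimination into $A'$ and then into $B'$ gives a left inverse $\pi$ of $\mathsf{pair}:\sum_{a'}B'(a')\to D$. Elimination into $\mathsf{pair}(\pi w)=w$ shows that $\pi$ is an inverse. For 1, eliminate into $*=w$. This proves (c). ∎

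### 3.5 The glued model

Let $\mathcal S$ be the CwF whose contexts are the objects of $\mathcal E$, whose types are maps into $\mathcal R$, and whose terms are sections. The functions $o'$ make $\mathcal S$ a stable model.

Let $\mathcal M$ be a model that is a full subcategory of $\mathcal K$, with the same types, terms, context extensions and instances. Consider spans $\mathrm y\Gamma\leftarrow\tilde\Gamma\to\Gamma'$ in $\mathcal E$, where $\Gamma\in\mathcal M$ and $\mathrm y$ is the Yoneda embedding.

A type over such a span consists of $A\in\mathrm{Ty}(\Gamma)$, a map $A':\Gamma'\to\mathcal R$, and a section $A^R$ of $\mathrm{Rel}(A,A')$ over $\tilde\Gamma$. Terms are triples in the same way. The extended span is
$$\mathrm y(\Gamma.A)\leftarrow\textstyle\sum_{\tilde\Gamma}|\mathbf A|\to\Gamma'.A'.$$
Let $\mathcal G_{\mathcal M}$ be the CwF of telescopes over the span $\mathrm y\diamond_{\mathcal M}\leftarrow\mathrm y\diamond_{\mathcal M}\to1$. Define its operations by
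$$\mathbf p\longmapsto\big(v,\ o'(p'),\ o^R(\mathbf p,v)\big),\qquad\text{where }v=o_\Gamma(p).$$

**Lemma 3.6.** $\mathcal G_{\mathcal M}$ is a model, and it is stable if $\mathcal M$ is. Its projections to $\mathcal M$ and $\mathcal S$ are morphisms. If $\diamond_{\mathcal M}$ is terminal in $\mathcal K$, then $\mathcal G_{\mathcal M}\to\mathcal M$ is a trivial fibration.

*Proof.* The functions $o'$ and $o^R$ are maps of $\mathcal E$, so they commute with substitution. Hence every call in $\mathcal G_{\mathcal M}$ has the value prescribed in §3.3. The operations are therefore well typed, and they are natural whenever $v$ is. The projections preserve them by definition. The last claim is functionality for the sorts $[\Gamma]\,\mathsf{ty}$ and $[\Gamma]\,A$. ∎

## 4. Making eliminators compute

Both ambient models have a class of monomorphisms called *cofibrations*. It is classified by an object $\mathsf{Cof}$ of strict propositions, which contains $\top$ and is closed under dependent conjunction. A family is fibrant and contractible exactly when it has an *extension operation* $\mathsf{ext}$, which extends each partial element defined on some $\psi:\mathsf{Cof}$.

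Fix an indexed polynomial. It consists of constructor symbols $c$, each with an output index, a fibrant type of positions, and an input index for each position.

An *algebra* is a family $X$ over the indices, with elements $\mathsf{con}(c,f)$ for each assignment $f$ of suitably indexed elements to the positions of $c$. A *displayed algebra* is a family $Y$ over $X$, with elements $\delta(c,f,g):Y(\mathsf{con}(c,f))$ for $g:\prod_kY(fk)$.

A *weak section* is a section $s$ of $Y$ with paths
$$\beta(c,f):\delta(c,f,s\circ f)=s(\mathsf{con}(c,f)).$$
A section is *strict* if these equations hold strictly. All of these data may depend on parameters. Call $X$ *projective* if, after any extension of the parameters, every fibrant and contractible displayed algebra has a strict section.

**Lemma 4.1.**

(a) Let $X$ be projective and $Y$ fibrant. Every weak section $(s,\beta)$ yields a strict section $s_1$. When the weak sections form a fibrant type, $(s_1,\mathsf{refl})=(s,\beta)$.

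(b) If there are no positions and $\mathsf{con}$ is a cofibration into the total object of $X$, then $X$ is projective.

(c) Every algebra $X_0$ receives a homomorphism from a projective algebra, with fibrant and contractible fibres.

*Proof.* (a) The contractible family $\sum_{y:Y(x)}(y=sx)$ is a displayed algebra, with operation
$$(g,h)\mapsto\big(\delta(c,f,g),\ \mathsf{ap}_{\delta(c,f,-)}(\mathsf{funext}\,h)\cdot\beta(c,f)\big).$$
A strict section of it consists of a strict section $s_1$ of $Y$ and a homotopy $h$ from $s_1$ to $s$ such that
$$h(\mathsf{con}(c,f))\equiv\mathsf{ap}_{\delta(c,f,-)}(\mathsf{funext}(h\circ f))\cdot\beta(c,f).$$
These are the data of the required path.

(b) Extend the partial section given by $\delta$.

(c) Define a family $Z$ over the elements of $X_0$ as an indexed W-type in the topos. An element of $Z(x)$ is a proposition $\psi:\mathsf{Cof}$ together with a triple $(c,f,g)$ defined on $\psi$, where $\mathsf{con}(c,f)\equiv x$ and $g:\prod_kZ(fk)$.

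Dependent conjunction flattens a partial element of $Z(x)$ to an element, so $Z$ has an extension operation. Taking $\psi=\top$ makes $X=\sum_xZ(x)$ an algebra over $X_0$.

Given $Y$ with an extension operation, define a section by structural recursion:
$$s\big(x,\psi,(c,f,g)\big):\equiv\mathsf{ext}\big[\psi\mapsto\delta\big(c,(f,g),s\circ(f,g)\big)\big].$$
Taking $\psi=\top$ shows that it is strict. ∎

## 5. Proof of Theorem A

Let $F:\mathcal C\to\mathcal D=L\mathcal C$ be the unit.

### 5.1 The ambient model

Let $\mathcal K$ contain $\mathcal C$ and $\mathcal D$ as disjoint full subcategories. For $\Delta\in\mathcal D$ and $\Gamma\in\mathcal C$, put
$$\mathcal K(\Delta,\Gamma)=\mathcal D(\Delta,F\Gamma),\qquad\mathcal K(\Gamma,\Delta)=\emptyset.$$
The types, terms and instances of the two models form presheaves on $\mathcal K$, with restriction along $F\Gamma\to\Gamma$ given by $F$. This makes $\mathcal K$ a CwF with terminal object $\diamond_{\mathcal C}$. The presheaf $\Phi=\mathrm y\diamond_{\mathcal D}$ is subterminal, and $\mathrm y\Gamma\times\Phi=\mathrm y(F\Gamma)$.

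Give the simplicial presheaves on $\mathcal K$ the injective model structure. Its cofibrations are all the monomorphisms, and its weak equivalences are objectwise. We use two facts from Shulman [S19].

- This model category interprets HoTT, with truncations and localizations.
- For each large enough inaccessible $\kappa$, it has a fibrant univalent universe classifying the $\kappa$-small fibrations. This universe has *realignment*: a classification given over a subobject of the base extends to the whole base.

Choose $\kappa_0$ above the sizes of $\mathcal K$, its presheaves and $\bigcirc\mathrm{Tm}$. Choose $\kappa_{n+1}$ above $\kappa_n$ and the size of $\mathcal V_n$, and a last inaccessible above all of these for $\mathcal V$. We may assume that the maps between the universes are inclusions. Indeed, factor each as a monomorphism followed by a trivial fibration, and pull the larger universe back along the latter.

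Surjectivity and $n$-connectedness are objectwise. This gives (H1) and the first case of (H4). The product $\prod_{a:A}X(a)$ at $\Gamma$ is computed by evaluating $X$ at $\Gamma.A$, which gives (H2). Hypothesis (H3) holds by the choice of $\kappa_0$. By Yoneda we also have:

$$\text{a merely inhabited fibrant family over a representable has a section.}\tag{3}$$

The image of a fibrant proposition is objectwise a union of components. So it is again a fibrant proposition, equivalent to the given one. We use this to take $\mathcal R$ and $\mathrm{Rel}(A,A')$ to be strict subobjects of $\mathcal V$ and of $A\times A'\to\mathcal V$.

### 5.2 Choosing strict operations

To each equation (β), (η) or (U) attach a subterminal $\varphi$. It is $\top$ if the equation is in $T$, it is $\Phi$ if the equation is in $T'$ only, and it is $\bot$ otherwise. Over $\varphi$, the instances in $\mathcal K$ are unique and satisfy the equation.

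**Proposition 5.1.** We can choose the $o'$ to satisfy all the equations, and the $o^R$ to satisfy each equation over its $\varphi$.

*Proof.* By Proposition 3.5(d), it suffices to define each $o^R$ of a former over a subobject. It then extends along the inclusion. We suppress the isomorphism between a fibration and the decoding of its classifying map.

*Step 1: products.* Let the primed package be the strict dependent product, with its abstraction and with $\beta'=\mathsf{refl}$. Put
$$D^R(f,f'):\equiv\prod_{\mathbf a}B^R\big(\mathsf{app}(f,a),f'a'\big),$$
and let $\mathsf{app}^R$ be evaluation. This relation is functional by Lemma 3.4. Proposition 3.5(d) gives a reflection with a fibrewise map to it. A fibrewise map of functional relations is an equivalence, so $D^R$ is a reflection.

Where (β) holds in $\mathcal K$, put $\lambda^R(\mathbf b):\equiv b^R$ and $\beta^R:\equiv\mathsf{refl}^R$. Then (β) holds there, and (η) holds wherever it holds in $\mathcal K$.

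*Step 2: the other packages.* The point constructors make $D'$ an algebra for a polynomial. They also make $D^R$ an algebra, indexed by the pairs $(w,w')$. For example, for $\mathsf W$ the symbols are the triples $(\mathbf a,f,f')$. The positions are the elements $\mathbf b:|\mathbf B(\mathbf a)|$, with input index $(\mathsf{app}(f,b),f'b')$, by Step 1. We arrange that $D'$ is projective, and that $D^R$ is projective over the $\varphi$ of (β).

For Id, take the ambient identity type and any relation package. There is one constructor and it has no arguments, so Lemma 4.1(b) applies to both.

For Σ, take the strict sum. Over $\varphi$, the projections defined by elimination in $\mathcal K$ form a strict retraction of $\mathsf{pair}$. Put
$$D^R(w,w'):\equiv\sum_{r:A^R(\pi_1w,\pi_1w')}B^R(\pi_2w,\pi_2w').$$
By Proposition 3.5, $\bigcirc$ inverts $\mathsf{pair}$, and hence also its retraction. So $D^R$ is a reflection. Glued pairing is injective, so Lemma 4.1(b) applies. Where (η) holds in $\mathcal K$, glued pairing is bijective, so (η) will follow from (β). The type 1 is treated in the same way, with $D'=1$ and $D^R=1$.

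For the remaining formers, choose any universal primed package and replace it using Lemma 4.1(c). Then do the same with the relation package. By univalence, each new algebra is equal to the old one. For pushouts, transport the path constructor along this equality.

*Step 3: solutions.* The point part of a primed solution is a weak section. Make it strict by Lemma 4.1(a). For pushouts, transport the remaining witness along the path given by that lemma.

Now work over $\varphi$, where both $j$ and $j'$ compute strictly. The relation components of the methods make
$$Y(\mathbf w):\equiv M^R(\mathbf w)(jw,j'w')$$
a displayed algebra over $D^R$.

For a glued element $\mathbf u=(u,u',u^R)$ of any glued type, consider the family
$$z\mapsto\mathrm{Id}^R\big(\mathbf u,(u,u',z)\big)(\mathsf{refl},\mathsf{refl}').$$
Its total space is contractible, by (2) for the sort $(y,\ p:\mathrm{Id}(u,y))$. So it is equivalent to the family $z\mapsto(u^R=z)$, with $\mathsf{refl}^R$ corresponding to $\mathsf{refl}$.

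Hence the pairs $(j^R,\beta^R)$ for the point constructors are equivalently weak sections of $Y$. A relation component of the solution exists by Proposition 3.5(d). By Lemma 4.1(a), its point part is equal to $(j_1^R,\mathsf{refl}^R)$ with $j_1^R$ strict. Use this pair, transporting the remaining witness as before.

*Step 4: levels.* Say that a type or relation has *level $n$* if it takes values in $\mathcal V_n$. We make the choices in Steps 1 and 2 so that parameters of level $n$ give packages of level $n$. The parameters of level $n$ form an increasing chain of subobjects. We choose successively over these subobjects, and then extend from their union.

There are two kinds of choice.

- We classify an explicit fibration: a product, a sum, a path object or the W-type of Lemma 4.1(c). It is $\kappa_n$-small over parameters of level $n$, so realignment applies.
- We extend a section of a contractible family of packages. The packages of level $n$ also form a contractible fibrant family. This is because $\mathcal R_n\to\mathcal R$ is an equivalence, as is the inclusion $\mathrm{Rel}_n(A,A')\to\mathrm{Rel}(A,A')$ of the relations of level $n$, for $A':\mathcal R_n$.

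*Step 5: universes.* Let $(\bar U,\overline{\mathrm{El}})$ be the transform of $(U_n,\mathrm{El}_n)$, taken of level 0. Put
$$U':\equiv\sum_{X:\mathcal R_n}\sum_{u:\bar U}(\overline{\mathrm{El}}\,u\simeq X),$$
and let $\mathrm{El}'$ be the first projection. This pair is equal to the transform. So it has relation components $(U_*^R,\mathrm{El}_*^R)$, which we take of levels $n+1$ and $n$. Replace them by the equivalent pair
$$U^R(u,u'):\equiv\sum_{R:\mathrm{Rel}_n(\mathrm{El}\,u,\mathrm{El}'u')}\ \sum_{r:U^R_*(u,u')}(\mathrm{El}^R_*r=R),$$
with $\mathrm{El}^R$ the first projection. Now $U_n$ has level $n+1$ and $\mathrm{El}_n$ has level $n$, in both components.

Consider a closure constant $[\Xi]\,(t:U_n,\ e:\mathrm{El}_nt\simeq B)$. By Step 4, $B'$ and $B^R$ have level $n$. At each $\xi'$, its transform consists of a point of the contractible type $\sum_{X:\mathcal R_n}(X\simeq B')$ and further data depending on $X$. Move that point to $(B',\mathrm{id})$ and transport the further data. The result satisfies (U). It is equal to the transform, so it has a relation component.

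At each glued $\boldsymbol\xi$, that relation component consists of a pair $(R,e^R)$ and further data depending on $R$. These pairs form a contractible type, by (2) for the sort $(X:\mathsf{ty},\ X\simeq B)$. Over $\varphi$, the pair $(B^R,\mathrm{id}^R)$ is a section of this type. Extend that section, and transport the further data to it. Then (U) holds over $\varphi$.

Axioms carry no equations, and we interpret them by their transforms. ∎

### 5.3 Conclusion

By Proposition 5.1, $\mathcal G_{\mathcal C}$ is a $T$-model. Likewise $\mathcal G_{\mathcal D}$ is a $T'$-model, since the apexes of its spans lie over $\Phi$. Note that its primed components are defined over all of $\mathcal K$.

Define $\rho:\mathcal G_{\mathcal C}\to\mathcal G_{\mathcal D}$ by applying $F$ to first components, keeping primed components, and restricting relation components to $\Phi$. It is a morphism because $F$ is one. The projections $p_{\mathcal C},p_{\mathcal D}$ satisfy $p_{\mathcal D}\rho=Fp_{\mathcal C}$.

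By Lemma 3.6 and cofibrancy, $p_{\mathcal C}$ has a section $s$. The universal property of $\mathcal D=L\mathcal C$ gives $t:\mathcal D\to\mathcal G_{\mathcal D}$ with $tF=\rho s$. Since $p_{\mathcal D}tF=F$, we have $p_{\mathcal D}t=\mathrm{id}$.

*Types.* Let $B$ be a type over $F\Gamma$. Then $tB=(B,B',B^R)$ lies over $\rho s\Gamma$. Apply surjectivity for the sort $[\Gamma]\,\mathsf{ty}$ to $B'$, and use (3) at $\diamond_{\mathcal C}$. This gives a glued type $(A,B',A^R)$ over $s\Gamma$.

Over $\Phi$ we now have two glued types with the same primed part. So the sort $[\Gamma]\,(A\simeq B)$ has a primed element, the identity. Surjectivity and (3) at $\diamond_{\mathcal D}$ give an equivalence $FA\simeq B$ in $\mathcal D$.

*Terms.* Let $b$ be a term of $FA$, with $tb=(b,b',b^R)$. Surjectivity and (3) give a glued term $(a,b',a^R)$ of $sA$. Over $\Phi$, the sort $[\Gamma]\,\mathrm{Id}(a,b)$ has the primed element $\mathsf{refl}$. Hence $\mathrm{Id}(Fa,b)$ is inhabited in $\mathcal D$.

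So $F$ is a weak equivalence. ∎

## 6. Proof of Theorem B

### 6.1 The ambient model

Let $\mathcal K$ be the initial model of $\mathsf{HoTT}$. Let $\mathcal E$ be the presheaves on $\mathcal K\times\square$, where $\square$ is the cube category of [CCHM]. Let $\mathbb I$ and $\mathsf{Cof}$ be the interval and the subobject classifier of cubical sets, both regarded as constant in $\mathcal K$.

The interval is connected, and multiplication by it preserves representables. The object $\mathsf{Cof}$ contains the face formulas. It is closed under disjunction, dependent conjunction, implication and $\forall i:\mathbb I$, since these operations preserve constancy in $\mathcal K$.

We use two known facts about this setting.

- The construction of [CCHM] applies to $\mathcal E$; see [OP, LOPS, CRS]. Families with a composition structure interpret cubical type theory, and are classified by cumulative univalent universes.
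- The universes are closed under homotopy pushouts. The underlying family of a pushout is freely generated by its constructors and by formal homogeneous compositions, compatibly with substitution [CHM, CRS].

Presheaves on $\mathcal K$ have only constant paths, so they are fibrant sets. Hypothesis (H1) holds because $\mathcal K$ is stable.

**Lemma 6.1.** For $A:\mathrm{Ty}$, the operation $\prod_{a:A}$ preserves homotopy pushouts and sequential colimits of families.

*Proof.* Since $\mathbb I$ and $\mathsf{Cof}$ are constant in $\mathcal K$, an open box in $X$ at stage $\Gamma$ is just an open box in the cubical set $X(\Gamma,-)$. So the pushout construction is performed separately at each $\Gamma$.

At $\Gamma$, the family $\prod_aX(a)$ is a pullback of the family $X$ at $\Gamma.A$. Pushouts commute with pullback. Hence the pushout of the products is strictly isomorphic to the product of the pushouts, compatibly with the constructors.

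For the same reason $\prod_a$ preserves countable coproducts. Sequential colimits are built from these and from pushouts. ∎

**Lemma 6.2.** Hypotheses (H2) and (H3) hold, and $\mathcal R$ is closed under Π.

*Proof.* The truncation $\|X\|$ is the sequential colimit of the join powers of $X$ [R]. By Lemma 6.1, $\prod_a$ preserves joins, and hence truncations. This gives (H2).

For (H3) we use Rijke's localization at compact types [R]. Index the generators as $S_i$, and let $c_i:X\to X^{S_i}$ be the constant maps. Let $k$ be the sum over $i$ of the pushout-products of $c_i$ with $S_i\to1$. The fibres of $k$ are joins $\mathrm{fib}_{c_i}(f)*S_i$. Let $X\to QX$ be the cobase change of $k$ along the evaluation map from its domain to $X$.

By construction, the square formed by $c_i$ for $X$ and for $QX$ has a diagonal filler. By Lemma 6.1, $(-)^{S_i}$ preserves sequential colimits. So $\bigcirc X:=\operatorname{colim}_nQ^nX$ is null. A join with $S_i$ is left orthogonal to null types, so $X\to\bigcirc X$ is the nullification. The construction stays within each universe.

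Now let $B:A\to\mathrm{Ty}$. By Lemma 6.1, the map
$$\prod_aB(a)\to\prod_a\bigcirc B(a)\tag{4}$$
is a sequential composite of cobase changes of maps with fibres of the form $Y*\prod_aS_{i(a)}$.

By the η-rules of $\mathcal K$, we have $\prod_aS_{i(a)}\cong\mathrm{Tm}(C)$, where $C$ is a product of singleton types. Function extensionality makes $C$ contractible in $\mathcal K$. A contraction exhibits $\mathrm{Tm}(C)$ as a retract of a generator. So this type is $\bigcirc$-connected, and so are its joins with other types. Therefore (4) is a reflection.

By η, the domain of (4) is $\mathrm{Tm}(\Pi(A,B))$, so its codomain lies in $\mathcal R$. By Lemma 3.4, every primed pair $(A',B')$ is merely the transform of some $(A,B)$. Then $\prod_{a'}B'(a')\simeq\prod_a\bigcirc B(a)$. ∎

All of Section 3 therefore applies.

### 6.2 $\mathcal S$ is a model of $\mathsf{Cub}$

A type of $\mathcal S$ is an ambient type with its composition structure, together with a witness that it lies in $\mathcal R$. The interval, faces, systems and composition are the ambient ones. We make each choice below once, in the generic context, so it commutes with substitution.

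**Π, Σ, Path and Id.** Use the ambient types, with witnesses from Proposition 3.5(c).

**Glue.** The type $\mathsf{Glue}\,[\psi\mapsto(B,e)]\,A$ is equivalent to $A$, so its type of witnesses is contractible. Choose a witness extending that of $B$ on $\psi$. Then the Glue type equals $B$ on $\psi$ as a type of $\mathcal S$.

All other equations for these five formers, including those for composition, are inherited from $\mathcal E$.

**Natural numbers.** The ambient natural numbers need not lie in $\mathcal R$. Take instead a universal package in $\mathcal R_0$, and let $(N',0,\mathsf{suc})$ be its replacement from Lemma 4.1(c). We must give $N'$ a composition structure that commutes with $0$ and $\mathsf{suc}$.

For $x:N'$, let $\mathsf{top}(x):\mathsf{Cof}$ be the proposition at the root of its tree. The constructors identify $1+N'$ with $\{x\mid\mathsf{top}(x)\}$.

An open box is a triple $(x,\psi,v)$, where $v:\mathbb I\to N'$ is defined on $\psi$ and starts at $x$. Since $N'$ is fibrant, the fillers of a box have an extension operation. We choose a filler $h(x,\psi,v)$ by structural recursion on $x$. Put
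$$\chi:=\mathsf{top}(x)\wedge\big(\psi\Rightarrow\forall i.\ \mathsf{top}(v\,i)\big)\ :\ \mathsf{Cof}.$$
Because $\mathbb I$ is connected, there are two disjoint cases on $\chi$.

- The box is constantly $0$. Prescribe the constant filler.
- The box is $\mathsf{suc}$ of a unique box $(x_0,\psi,v_0)$, where $x_0$ is a subtree of $x$. Prescribe $\mathsf{suc}\circ h(x_0,\psi,v_0)$.

Let $h(x,\psi,v)$ be the extension of this partial filler, and define composition as its endpoint. For a box that is constantly $0$ or a successor we have $\chi=\top$. So both composition equations of [CCHM] hold.

With this composition structure, $N'$ is still a universal package and a projective algebra. Proposition 3.5(b) and Lemma 4.1(a) give an eliminator into all types of $\mathcal S$, with judgmental computation rules.

**Universes.** Provisionally interpret all constants by their transforms. Take the transforms $(\bar U_n,\overline{\mathrm{El}}_n)$ in $\mathcal R_0$, and put
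$$\mathsf{in}_n(X):=\sum_{u:\bar U_n}(\overline{\mathrm{El}}_nu\simeq X).$$
The transform of univalence says that $\mathsf{in}_n(X)$ is a proposition. The transforms of the closure constants say that $\mathsf{in}_n$ is closed under Π, Σ and identity types, and holds of $N'$. For $i<n$, they also say that $\mathsf{in}_n$ holds of $\bar U_i$ and follows from $\mathsf{in}_i$.

Define
$$U_n':=\sum_{X:\mathcal R_n}\ \prod_{m\ge n}\mathsf{in}_m(X),$$
with $\mathrm{El}'_n$ the first projection. This pair is equivalent to $(\bar U_n,\overline{\mathrm{El}}_n)$, and $U'_n$ is small for $\mathcal V_{n+1}$.

To form a code, apply the former of $\mathcal S$ to the first components, and the closure property of $\mathsf{in}_m$ to the $m$-th witnesses. For Glue, choose the $m$-th witness to extend the given one on $\psi$, as above. Lifting forgets the initial witnesses. Thus decoding is strict, the Glue code satisfies its boundary equation, and lifting commutes with the codes.

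Finally, define composition in $U'_n$ from the Glue code by the formula of [CCHM]. The required equation then holds by definition. With this composition structure, $U_n'$ is still equivalent to $\bar U_n$. So it lies in $\mathcal R$ and has a code in $U'_{n+1}$.

### 6.3 Conclusion

The translation $\tau$ now makes $\mathcal S$ a model of $\mathsf{HoTT}_w$. Its operations are natural, so their values in the generic contexts are functions $o'$. We use these functions in Section 3, and check that the relation components $o^R$ exist.

- For the formers, they exist by Proposition 3.5(d).
- For the universes, they exist because $(U'_n,\mathrm{El}'_n)$ is equal to the transform.
- For the closure constants and univalence, the primed sorts are propositions, so (2) applies.

Lemma 3.6 gives a $\mathsf{HoTT}_w$-model $\mathcal G_{\mathcal K}$ with morphisms to $\mathcal K$ and $\mathcal S$.

Using Π, it suffices to treat closed types. Let $F$ be the morphism from the initial $\mathsf{HoTT}_w$-model to $\mathcal K$. By initiality, a closed type $A$ of $\mathsf{HoTT}_w$ gives a glued type $(FA,[\![\tau A]\!],A^R)$, where $[\![-]\!]$ is the interpretation in $\mathcal S$.

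Suppose that $\tau A$ is inhabited in $\mathsf{Cub}$. Then $[\![\tau A]\!]$ has a global element. Since $A^R$ is surjective, so does $\|\mathrm{Tm}(FA)\|$. The image of $\mathrm{Tm}(FA)\to1$ is a subterminal presheaf on $\mathcal K$, hence a fibrant proposition, so it too has a global element. Evaluating at the empty context gives a closed term of $FA$ in $\mathsf{HoTT}$. By Theorem A, $A$ is inhabited in $\mathsf{HoTT}_w$.

Finally, let $A$ be a closed type of $\mathsf{HoTT}$. Theorem A gives $A\simeq FA_0$ for some $A_0$. If $\tau A$ is inhabited, then so is $\tau FA_0$. By the previous paragraph $FA_0$ is inhabited, and hence so is $A$. ∎

## 7. Function extensionality is necessary

**Proposition 7.1.** Take stable Id and Π, with (β) and (η) for Π but without the second Π-problem. Adding (β) for Id is not conservative over the model freely generated by one closed type $A$.

*Proof.* We give a model in families of abelian groups. A context is a set $\Gamma_0$ with groups $\Gamma_1(\gamma)$. A type consists of sets $A_0(\gamma)$ and groups $A_1(\gamma,a)$. A term consists of elements $a_0(\gamma)$ and homomorphisms $\Gamma_1(\gamma)\to A_1(\gamma,a_0\gamma)$. Context extension uses sums of sets and direct sums of groups.

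Products satisfying β and η are given by
$$\Pi_0=\prod_a\sum_b\mathrm{Hom}\big(A_1(a),B_1(a,b)\big),\qquad\Pi_1(f)=\prod_aB_1\big(a,\mathrm{pr}_1f(a)\big).$$
Let $\mathrm{Id}(x,y)$ be the truth value of $x_0=y_0$, with the zero group. Let the eliminator send the method $(d_0,d_1)$ to $(d_0,0)$. This is stable, and it satisfies the propositional computation rule.

Interpret $A$ as a point with group $\mathbb Z$. For $u:A$, let $j_u$ be the eliminator based at $u$, with constant motive $A$ and method $u$. The terms $\lambda u.\,u$ and $\lambda u.\,j_u(u,\mathsf{refl})$ denote the identity and the zero endomorphism of $\mathbb Z$. So their identity type is empty. With (β) for Id, it is inhabited by $\mathsf{refl}$. ∎
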